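# Airy fluctuations at the rough-to-frozen boundary of non-integrable dimer models

Claude

*Autonomous unpublished manuscript*

**Abstract.** At the boundary of a facet, the level lines of a random surface are expected to converge to the Airy line ensemble, whether or not the model is exactly solvable. We prove this for dimers on the hexagonal lattice with a plaquette interaction of fixed strength $\lambda$. In a hexagonal domain, on any compact arc of the frozen boundary away from the sides and for small $\lambda$ of either sign, we show that the boundary is a $C^2$ curve, that the limit shape obeys the Pokrovsky-Talapov law, and that the level lines converge at every point to the Airy line ensemble. In an arbitrary domain, the Pokrovsky-Talapov law at a point implies the Airy limit there, also for repulsion of any strength. For $\lambda\le0$ the centering is deterministic, so the facet edge has Tracy-Widom fluctuations of order $L^{1/3}$. For $\lambda>0$ it is a function of the configuration outside a mesoscopic box. The proof is a multiscale improvement of flatness, which needs no control of the fluctuations in the bulk.

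## 1 Introduction

A large random surface often splits into flat facets and curved rough regions. Two universal laws are expected where they meet. The macroscopic height leaves the facet as the power $3/2$ of the distance, which is the Pokrovsky-Talapov (PT) law. The level lines fluctuate on the scale $L^{1/3}$ over distances $L^{2/3}$, and converge to the Airy line ensemble [PS, CH].

The Airy limit is known for determinantal models such as the Aztec diamond, the crystal corner and uniform tilings of polygons [J, FS, P, AH1]. It was recently obtained for alternating sign matrices and the domain-wall six-vertex model [Li, LZ], and for Markov chains satisfying dynamical loop equations [HXX]. These proofs use exact identities of the model. For general ordered random walks it is known when the number of walks grows slowly with their length [DFW], a regime with no macroscopic rough region.

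Interacting dimers are a basic non-integrable test case. Their bulk fluctuations were analyzed by Renormalization Group methods in [GMT]. Giuliani, Mastropietro, Renzi and Toninelli [GMRT] then proved the PT law for the free energy on the torus, at weak coupling and at a symmetric point of the phase boundary. They argued heuristically that this should imply the exponent $1/3$, and left the scaling limit of the level lines open.

Aggarwal and Huang [AH2] characterized the Airy line ensemble by its Gibbs property and the parabolic shape of its top curve. They pointed out that an application to general surfaces requires a local law at the facet edge. They asked whether this could come from an induction on scales, as it does in the bulk [A].

We carry out such an induction for the model of [GMRT], and obtain the Airy limit on a curved frozen boundary.

### 1.1 Model and results

Represent the faces of the hexagonal lattice by points $f=(t,x)\in\mathbb Z^2$, with neighbors $f\pm e_j$, where $e_1=(0,1)$, $e_2=(1,0)$, $e_3=(-1,-1)$. A dimer configuration, or lozenge tiling, is encoded by an integer height function $h$ with
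$$\eta_j(f):=h(f+e_j)-h(f)+\delta_{j1}\in\{0,1\}.$$
Here $\eta_j(f)$ indicates a dimer between $f$ and $f+e_j$. In a finite region $R$ with prescribed boundary heights, set
$$\mathbb P(h)\propto\exp\Big(\lambda V(h)-\frac\alpha L\sum_fh(f)\Big),\qquad V(h)=\sum_f\sum_{j=1}^3\eta_j(f-e_j)\eta_j(f).\tag{1.1}$$
Thus $V$ counts the pairs of dimers in $R$ on opposite sides of a face, as in [GMRT], and $\alpha$ is a volume tilt.

Consider a facet on which $h=0$, lying above the rough region. Near it, the level lines are $x_k(t)=\max\{x:h(t,x)\ge k\}$ for $k\ge1$. The paths $X_k=x_k+k$ have steps in $\{0,1\}$ and satisfy $X_1\ge X_2\ge\cdots$. We call such families *admissible*.

Put the origin of time at the point of observation. A *frame* is a triple $F=(a,v,\kappa)\in\mathbb R\times(0,1)\times(0,\infty)$. Define $p_t$ and $m_v$ by
$$\frac{p_t}{1-p_t}=\frac v{1-v}e^{\alpha(t-1/2)/L},\qquad m_v(0)=0,\qquad m_v(t)-m_v(t-1)=p_t,$$
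so that $m_v(t)=vt$ if $\alpha=0$. With $\sigma^2=v(1-v)$ and linear interpolation in time, let
$$\zeta=\Big(\frac{\sigma^4L}{4\kappa}\Big)^{1/3},\qquad \ell=\frac{2\zeta^2}{\sigma^2},\qquad \mathcal L^F_k(s)=\frac{X_k(\ell s)-a-m_v(\ell s)}{\zeta}.\tag{1.2}$$

Let $\mathcal A$ be the stationary Airy line ensemble. We say that *the edge is Airy in the frames $F_L$*, which may be random, if the conditional law of $\mathcal L^{F_L}$ given $F_L$ converges in probability to the law of $(\mathcal A_k(s)-s^2)_{k\ge1}$. The topology is that of locally uniform convergence of each line.

*The non-interacting case.* Let $R$ be a hexagon with sides proportional to $L$, with $h=0$ in its top corner. For $\lambda=\alpha=0$, the rescaled height $h(L\,\cdot)/L$ converges to a limit shape $H_0(\mathsf t,\mathsf x)$, and macroscopic deviations have probability at most $e^{-cL^2}$ [CLP, CKP]. The top facet is bounded by an arc $\mathsf x=g_0(\mathsf t)$ of the inscribed ellipse. Let $I_0$ be the open time interval between its two tangency points.

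Inside the ellipse, $-\partial_{\mathsf x}H_0=\pi^{-1}\arg\frac z{1-z}$, where $z,\bar z$ are the slopes of the two complex tangents through the point [KO]. At depth $\mathsf d$ below the arc, $z=g_0'+i\sqrt{-2g_0''\mathsf d}+O(\mathsf d)$. Hence $(H,g)=(H_0,g_0)$ satisfies the PT law in the form
$$H(\mathsf t,g(\mathsf t)-\mathsf d)=\frac{4\sqrt\kappa}{3\pi\sigma^2}\,\mathsf d^{3/2}(1+o(1)),\qquad g'=v,\quad g''=\alpha\sigma^2-2\kappa.\tag{1.3}$$

*The interacting case.* Our main results are the following.

**Theorem 1.** *Fix the shape of the hexagon and a compact interval $I\subset I_0$. There is $\lambda_0>0$ such that the following holds for $|\lambda|,|\alpha|\le\lambda_0$.*

1. *Let $H$ be any subsequential limit in law of $h(L\,\cdot)/L$. Almost surely, the boundary of $\{H=0\}$ over $I$ is the graph of a $C^2$ function $g$ with $g''<0$, and (1.3) holds uniformly on $I$.*
2. *At any times $t_L$ with $t_L/L\in I$, the edge is Airy in frames whose parameters $(v_L,\kappa_L)$ stay in a compact subset of $(0,1)\times(0,\infty)$.*

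*If $\lambda\le0$, then $H$ and the frames are deterministic. In particular $(X_1(t_L)-a_L)/\zeta_L$ converges to the GUE Tracy-Widom law, with $\zeta_L\asymp L^{1/3}$.*

**Theorem 2.** *Given $\alpha\in\mathbb R$, $v\in(0,1)$ and $\kappa>0$, there is $\lambda_0>0$ such that the following holds for every $\lambda\in(-\infty,\lambda_0]$. Let $R_L$ be arbitrary regions such that $R_L/L$ contains a fixed neighborhood $U$ of the origin. Suppose that:*

- *$h(L\,\cdot)/L$ converges in probability, uniformly on $U$, to a deterministic $H$;*
- *there is a continuous $g(\mathsf t)=v\mathsf t+(\alpha\sigma^2/2-\kappa)\mathsf t^2+o(\mathsf t^2)$ such that, for each $\eta>0$, $h(L\,\cdot)$ vanishes on $U\cap\{\mathsf x\ge g(\mathsf t)+\eta\}$ with probability tending to one;*
- *the first relation in (1.3) holds as $\mathsf t\to0$ and $\mathsf d\downarrow0$.*

*Then the edge at the origin is Airy in frames $(a_L,v_L,\kappa)$ with $v_L\to v$ in probability. They are deterministic if $\lambda\le0$.*

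**Remark.**

1. The coupling is fixed as $L\to\infty$, and the number of lines is of order $L$.
2. By symmetry, Theorem 1 holds on all six arcs.
3. For $\lambda>0$ the lines attract each other and the FKG lattice condition fails. In this case we do not prove that the frames can be chosen deterministically. The gaps $X_1-X_k$ do not involve the centering. In Theorem 2 they therefore converge to the Airy gaps, with deterministic normalization, for both signs of $\lambda$.

#### 1.1.1 Origin of the Airy limit

The top $n$ lines have density of order $\rho=(n/L)^{1/3}$, and the interaction changes their free energy by a relative amount $O(\rho)$. This error is summable over geometric scales.

In the variable $r\propto k^{1/3}$, a small perturbation $u$ of the PT profile solves
$$\mathcal Du:=u_{ss}+u_{rr}+\frac2ru_r=0.\tag{1.4}$$
This is the axially symmetric Laplace equation in four dimensions, and the facet edge $r=0$ is a removable singularity. Only the modes $1$, $s$ and $3s^2-r^2$ fail to contract as we zoom in. They are absorbed in the three parameters of the frame, which act as running coupling constants.

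The proof makes this rigorous by improvement of flatness, in the spirit of De Giorgi and Savin [Sav]. The barriers are non-colliding random walks. Comparison with solvable ensembles is also central in [AH1, AH2].

#### 1.1.2 Generalizations and perspectives

Tangency points, cusps and the rough-smooth boundary are not treated here, nor is uniqueness of the limit shape. At strong repulsion, Theorem 2 reduces the Airy limit to a macroscopic statement, which we verify only at weak coupling.

### 1.2 Organization of the work

Sections 2.1 and 2.2 introduce the scales and an exchange inequality that replaces monotone coupling. Section 2.3 performs the induction. Section 2.4 identifies the microscopic limit, and Section 2.5 concludes. Appendix A proves the estimates on the barriers, and Appendix B proves a deterministic regularity lemma.

## 2 Proof of Theorems 1 and 2

### 2.1 Setting up the multiscale analysis

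Throughout, $\lambda\le\lambda_0$ and $\lambda_+=\max(\lambda,0)$. Constants depend only on a bound for $|\alpha|$ and on a compact set containing the parameters $(v,\kappa)$. No exponent is optimized.

A *site* is a pair $(k,t)$. Its neighbors are $(k\pm1,t)$ and $(k,t\pm1)$, omitting row $0$. We write $\partial D$ for the set of neighbors of $D$ outside $D$. A *contact* of $X$ is a site with $X_k(t)=X_{k+1}(t)$, and this common value is its *position*.

Given a frame $F$ and a real scale $n\ge1$, set
$$\rho=(n/L)^{1/3},\qquad T=\ell n^{1/3}\asymp\rho L,\qquad \xi=\zeta n^{2/3}\asymp\rho^2L,$$
so that $2\xi^2=\sigma^2nT$. Give the site $(k,t)$ the coordinates $s=t/T$ and $r=(3\pi k/2n)^{1/3}$. The profile
$$\Pi^F_k(t)=a+m_v(t)-\xi(s^2+r^2)$$
does not depend on $n$.

The *box* is $\{k\le n,\ |t|\le T\}$. We call $X$ *$\epsilon$-flat* at scale $n$ in $F$ if $|X-\Pi^F|\le\epsilon\xi$ on the box. We call it *$\epsilon$-regular* if, in addition, the number $\mathcal C$ of contacts in the box satisfies $\lambda_+\mathcal C\le n^2$.

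Define
$$d=d_n(F,F')=\frac{|a-a'|}{\rho^2L}+\frac{|v-v'|}\rho+|\kappa-\kappa'|.$$
We have $m_{v'}(t)-m_v(t)=(v'-v)t(1+O(|t|/L))$. Hence, for small $\rho$ and $|s|,r\le2$, the difference $\Pi^{F'}-\Pi^F$ is $O(d\xi)$. More precisely,
$$\frac{\Pi^{F'}-\Pi^F}\xi=\frac{a'-a}\xi+\frac{(v'-v)T}\xi s-\frac{\kappa'-\kappa}{3\kappa}(3s^2-r^2)+O(d^2+\rho d).\tag{2.1}$$
Conversely, if the two profiles differ by $O(\epsilon\xi)$ along one row of the box for $|s|\le1/2$, then $d=O(\epsilon)$. To see this, compare their odd parts in $t$, then their second differences, then their values at $0$.

The induction starts from a deterministic scale $n_*$, frame $F_*$ and small number $\epsilon_*$, with $\rho_*\le\epsilon_*^{1000}$. All frames considered have $\ell$ and $\zeta$ within one percent of those of $F_*$.

Write $y=x-a_*-m_{v_*}(t)$, and assume that the window $\{|t|\le2T_*,\ |y|\le10\xi_*\}$ lies in the interior of $R$. Let $\mathcal G$ be the event that, in this window, $h=0$ for $y\ge2\xi_*$ and $h>n_*$ for $y\le-9\xi_*$. Let $\mathcal F\subset\mathcal G$ be the event that, moreover, $X$ is $\epsilon_*$-flat at scale $n_*$ in $F_*$.

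On $\mathcal F$, any admissible modification inside the initial box that raises no line by more than $\xi_*$ produces another tiling in $\mathcal G$. Conditional probabilities given the values outside a set of sites are understood within $\mathcal G$.

### 2.2 An exchange inequality

Under these modifications, $\sum_fh(f)-\sum_{k,t}X_k(t)$ is constant. Also, up to a constant,
$$V=\#\{\text{contacts}\}+\#\{\text{straight triples of contacts}\}.\tag{2.2}$$
A straight triple consists of contacts at $(k,t-1),(k,t),(k,t+1)$ whose positions form an arithmetic progression. Indeed, the terms $j=1$ in (1.1) contribute $(X_k-X_{k+1}-1)_+$ for each gap, and the total number of empty positions in a column is fixed. The terms $j=2,3$ count pairs of adjacent lines that make two equal steps together.

A *reference measure* is a measure on finite admissible families on a time interval $[t_1,t_2]$ of the form
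$$\mu(Y)=\Phi(Y(t_1),Y(t_2))\exp\Big(-\frac\alpha L\sum_{k,t}Y_k(t)\Big).$$
Call a walk with independent Bernoulli$(p_t)$ steps a *$v$-walk*. By summation by parts, the law of independent $v$-walks, restricted to admissible families, is a reference measure.

Let $D$ be a subset of the initial box such that $Y$ is defined on $D\cup\partial D$. Suppose that $X\le Y$ on $\partial D$. Let $X^-$ be $X$ with its values on $D$ replaced by $X\wedge Y$. Let $Y^+$ be $Y$ with its values on $D$ replaced by $X\vee Y$. Both are admissible. A contact of $X$ is *lost* if it is not a contact of $X^-$. A lost contact $(k,t)$ is *cut* if $Y_{k+1}(t)<X_k(t)<Y_k(t)$.

**Lemma 1.** *Let $A\subset\mathcal F$ be a set of tilings that agree off $D$. Let $B$ be a set of families without contacts, with $X\le Y$ on $\partial D$ for all $X\in A$, $Y\in B$. Let $B^+$ be the set of the resulting $Y^+$. If every pair has at most $K$ lost contacts, then*
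$$\mathbb P(A\mid\text{values off }D)\,\mu(B)\le e^{4\lambda_+K}\mu(B^+).$$
*If we only assume at most $K$ cut contacts, the same holds with $\mu(B^+)$ replaced by $\mu(e^{4\lambda_+\mathcal C};B^+)$, where $\mathcal C$ counts contacts. The statements with the order reversed also hold, provided $Y\le X+\xi_*$ on $D$.*

*Proof.* Since $Y$ has no contacts, every contact of $X^-$ is a contact of $X$ at the same position. A contact belongs to at most three triples. Hence, by (2.2),
$$0\le V(X)-V(X^-)\le4\,\#\{\text{lost contacts}\}.$$
A lost contact has $Y_{k+1}(t)<X_k(t)$, so it is either cut or a contact of $Y^+$. Finally, $X^-+Y^+=X+Y$ on $D$. Therefore
$$\mathbb P(X)\mu(Y)\le e^{4\lambda_+K}\,\mathbb P(X^-)\mu(Y^+),$$
with the extra factor $e^{4\lambda_+\mathcal C(Y^+)}$ in the second case.

The four functions theorem [AD] states that nonnegative functions on a finite distributive lattice with $f_1(x)f_2(y)\le f_3(x\wedge y)f_4(x\vee y)$ satisfy $\sum f_1\sum f_2\le\sum f_3\sum f_4$. Apply it to the values on $D$, with $Y$ fixed off $D$. Then sum over the values of $Y$ off $D$. The reversed case is identical. ∎

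We use two facts about $v$-walks.

**(W1)** Let $w$ be large, and let $f$ vanish initially and have slope $O(1/w)$. A $v$-walk stays within $w$ of its mean plus $f$ for $\Theta$ steps with probability at least $e^{-C(1+\Theta/w^2)}$. This follows from the invariance principle on blocks of $w^2$ steps.

**(W2)** Independent $v$-walks stay ordered, and have at least $K$ contacts before the final time, with probability at most $e^{-cK}$. Indeed, $j$ simultaneous contacts contain $j/2$ disjoint pairs, and each pair crosses at the next step with probability at least $c$. So the exponential of $c$ times the number of past contacts, killed at the first crossing, is a supermartingale.

The next lemma says that a few lines cannot escape into the facet.

**Lemma 2.** *Let $m=\mathrm{const}+m_v$ and $[t_1,t_2]\subset[-T_*,T_*]$, with $t_2-t_1\le\Theta$. Let $k\le\min(c\Theta,n_*/2)$ and $M\ge2$. If $\lambda_0$ is small, the following holds on $\mathcal F$ outside an event of probability $e^{-k}$, also conditionally on the rows of index at least $2k$.*

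*Suppose that $X_1\le m$ at $t_1$ and $t_2$, that $X_k\le m$ on $[t_1,t_2]$, and that the number $K$ of contacts above $m$ in this interval satisfies $\lambda_+K\le Mk^2$. Then $X_1\le m+C\sqrt{k\Theta}\log M$ on $[t_1,t_2]$.*

*Proof.* We may assume $k=2^q$. Suppose that $X_j\le m$ for some even $j\le k$, that $X_1\le m$ at both ends, and that at most $K$ contacts lie above $m$. We claim that for $K'\ge C_0(j^2+\lambda_+K)$, outside an event of probability $e^{-cK'}$:

- (i) at most $K'$ contacts lie above $m+10\sqrt{j\Theta}$;
- (ii) $X_{j/2}\le m+\sqrt{K'\Theta/j}$.

Let $w=\lceil\sqrt{\Theta/j}\rceil$. Start $j$ independent $v$-walks at $\lceil m(t_1)\rceil+3w(j+1-i)$, $i\le j$. Let $B$ be the event that each stays within $w$ of its mean. On $B$ they have no contacts and lie between $m$ and $m+10\sqrt{j\Theta}$. By (W1), $\mu(B)\ge e^{-Cj^2}$.

Apply Lemma 1 with $D=[1,j-1]\times(t_1,t_2)$. All lost contacts lie above $m$. If (i) fails, then $Y^+$ has $K'$ contacts, which has measure at most $e^{-cK'}$ by (W2). If (ii) fails, the centered sum of the first $j/2$ lines of $Y^+$ reaches $\frac14\sqrt{K'\Theta j}$. This has measure at most $e^{-K'/4}$ by Hoeffding's maximal inequality. The claim follows for large $C_0$.

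We now iterate, raising $m$ at each step. Take $\lambda_0\le1/(6C_0)$ and a large $C'$. First use (i) with $j=k$ and $K'=2^iC'k^2$, for $i=\lceil\log_2M\rceil,\dots,0$. Then use (i) and (ii) with
$$j=2^i,\qquad K'=C'k\,2^i\big(2^{-(q-i)/2}+2^{-i/2}\big),\qquad i=q,\dots,1.$$
Consecutive values of $K'$ have ratio at most $3$, so the claim applies each time. The total increase of $m$ is at most $C\sqrt{k\Theta}\log M$. The failure probabilities sum to at most $e^{-2k}$. ∎

Now fix a scale $n\le n_*$ and a small $\epsilon$. Condition on the rows $k\ge\lfloor n\rfloor$. Choose a frame $\widehat F$ in which row $\lfloor n\rfloor$ satisfies the flatness bound, if there is one. If $X$ is $\epsilon$-flat in any frame $F$, then $d_n(F,\widehat F)\le C\epsilon$. Hence, in the coordinates of $\widehat F$,
$$u:=\frac{X-\Pi^{\widehat F}}{\epsilon\xi}\quad\text{satisfies}\quad|u|\le C_1\quad\text{for }|s|\le\tfrac34,\ k\le n.\tag{2.3}$$
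This conditioning avoids a union bound over frames. Put $\Omega=\{|s|\le\frac12,\ r\le\frac12\}$.

**Lemma 3.** *Under this conditioning, let $A\subset\mathcal F$ be an event on which (2.3) holds, with at most $K$ contacts in that range. For every set $E$,*
$$\mathbb P(A,\ X|_\Omega\in E)\le e^{Cn^2+4\lambda_+K}\mu(Y|_\Omega\in E).$$
*Here $\mu$ is the law of $\lfloor n\rfloor$ independent $\hat v$-walks on $|s|\le3/4$ with suitable fixed starting points, restricted to admissible families.*

*Proof.* Let $\chi$ equal $-1$ for $|s|\le1/2$ and $1$ at $|s|=3/4$, and be affine in between. Let $B$ be the event that each $Y_k$ stays within $\xi/(12n)\asymp1/\rho$ of
$$\hat a+m_{\hat v}(t)+\xi\big(\chi(s)-k/(4n)\big).$$
By (W1), $\mu(B)\ge e^{-Cn^2}$. On $A\times B$ we have $X\le Y$ at both ends and on the last row, while $X\ge Y$ on $\Omega$. Thus $Y^+=X$ on $\Omega$, and Lemma 1 applies. ∎

Together with (W2), this gives, on $A$ and outside an event of probability $e^{-n^2}$,
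$$\#\{\text{contacts in }\Omega\}\le C(n^2+\lambda_+K).\tag{2.4}$$

### 2.3 Improvement of flatness

**Proposition 4.** *There are $\vartheta,\epsilon_0,\lambda_0,C>0$ with the following property. Let $n\le n_*$, $\epsilon\le\epsilon_0$ and $\max(1/n,\rho)\le\epsilon^{1000}$. Outside an event of probability $e^{-\sqrt n}$, if $X\in\mathcal F$ is $\epsilon$-regular at scale $n$ in some frame $F$, then it is $\epsilon/2$-regular at scale $\vartheta^3n$ in a frame $F'$ with $d_n(F,F')\le C\epsilon$.*

The proof rests on two lemmas, proved in the appendices.

#### 2.3.1 The barriers

Let $t_0<t_1<t_2$ and $\Theta=t_2-t_0$, with $t_1-t_0\ge\Theta/2$. Let the numbers $\bar p_t$ lie in a fixed compact subset of $(0,1)$ and be constant for $t\le t_1$.

Let $\mathbb Q$ be the law of $N$ non-colliding Bernoulli walks with $Y_k(t_0)=0$. That is, $y_k=Y_k-k$ makes the step $e\in\{0,1\}^N$ at time $t$ with probability
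$$\frac{\Delta(y+e)}{\Delta(y)}\prod_k\bar p_t^{\,e_k}(1-\bar p_t)^{1-e_k},\qquad \Delta(y)=\prod_{i<j}(y_i-y_j).\tag{2.5}$$
Let $\bar m(t)$ and $\tau(t)$ be the sums of $\bar p$ and of $\bar p(1-\bar p)$ over $(t_0,t]$. Put $\Xi=\sqrt{N\Theta}$, and define the semicircle quantiles
$$\Gamma_k(t)=\bar m(t)+2\sqrt{N\tau(t)}\cos\phi_k,\qquad \phi_k-\sin\phi_k\cos\phi_k=\pi k/N.$$

Consider families on $[t_1,t_2]$ with $|Y_k(t_1)-\bar m(t_1)|\le3\Xi$ for all $k$. Among these:

- $B_\delta$ consists of those without contacts such that $|Y_k-\Gamma_k|\le\delta\Xi$ at all times, for all $k\le N/2$;
- $B'_\delta$ consists of those such that $|Y_k-\Gamma_k|>\delta\Xi$ at some time, for some $k\in[\delta^{3/2}N,N/2]$.

**Lemma 5.** *If $\lambda_0$ and $\delta$ are small and $\max(1/N,N/\Theta)\le\delta^{30}$, then*
$$\mathbb Q(B_\delta)\ge e^{-\delta^6N^2},\qquad \mathbb Q(e^{4\lambda_0\mathcal C};B'_\delta)\le e^{-\delta^6N^2}.$$
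*The threshold for $\lambda_0$ does not depend on $\delta$.*

#### 2.3.2 A deterministic regularity lemma

The space
$$\mathcal P=\{c_0+c_1s+c_2(3s^2-r^2)+c_3(s^3-sr^2)+c_4/r\}$$
consists of solutions of (1.4). Fix a dense sequence $P_1,P_2,\dots$ in $\mathcal P$ with $c_3\ne0$, whose members with $c_4=0$ are dense in $\{c_4=0\}$.

Let $J$ be an integer and let $k_0$ be a row with $r\le1/J$. Consider the following properties of $u$.

**(a)** Let $P\in\{P_1,\dots,P_J\}$. Let $D$ be any set of sites in $\Omega$, contained in $\{r\ge1/J\}$ if $c_4\ne0$. Then at every site of $D$ with $k\ge k_0$,
$$\min_{\partial D}(u-P)-1/J\le u-P\le\max_{\partial D}(u-P)+1/J.$$

**(b)** For each site $p\in\Omega$ with $k<k_0$, there are sites $p',p''$ in row $k_0$, within distance $1/J$ of $p$, such that $u(p')-1/J\le u(p)\le u(p'')+1/J$.

**Lemma 6.** *There is $C_2=C_2(C_1)$ such that for every $\vartheta<1/8$ there is $J$ with the following property. If the grid of sites has mesh at most $1/J$, and (2.3), (a) and (b) hold, then*
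$$|u-c_0-c_1s-c_2(3s^2-r^2)|\le C_2\vartheta^3\quad\text{for }|s|,r\le2\vartheta,$$
*for some coefficients with $|c_i|\le C_2$.*

#### 2.3.3 Proof of Proposition 4

Fix $\vartheta$ so small that $C_2\vartheta\le1/8$, and take $J$ from Lemma 6. Let $k_0=\lceil\epsilon^{5/2}n\rceil$. We condition as in (2.3), use the frame $\widehat F$, and drop the hats. We verify (a) and (b) on the event of $\epsilon$-regularity. In these two verifications constants may depend on $J$, which affects only $\epsilon_0$.

*Property (b).* The lower bound holds because the lines are ordered and $r^2=O(\epsilon^{5/3})$ for $k\le k_0$.

For the upper bound, take $s_0,b\in\epsilon\mathbb Z$ with $|s_0|\le0.6$ and $|b|\le C_1+1$. With $v'=v-2s_0\xi/T$, a translate $m$ of $m_{v'}$ satisfies
$$\xi^{-1}(m-a-m_v)=-s^2+(s-s_0)^2+\epsilon b+O(\rho).$$
At the ends of the interval $|s-s_0|\le\epsilon^{1/3}$ we have $X_1\le m$, by (2.3). If $u\le b-\epsilon$ along row $k_0$ in this interval, then $X_{k_0}\le m$ there. Lemma 2, with $\Theta=T$ and $M=\epsilon^{-5}$, then gives
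$$X_1\le m+C\epsilon^{5/4}\log(1/\epsilon)\,\xi.$$
A union bound over $s_0$ and $b$ proves (b) outside an event of probability $C\epsilon^{-2}e^{-k_0}$.

*Property (a).* Fix $P$, with coefficients $c_i$. We may assume $c_3>0$: the map $Y_k(t)\mapsto Y_k(-t)+t$ preserves reference measures, exchanges $m_v$ and $m_{1-v}$, and reverses $s$. Put
$$S=\frac1{2c_3\epsilon},\qquad \varkappa=1-3c_2\epsilon,\qquad N=\lfloor8\varkappa^2S^3n\rfloor,\qquad \bar v=v+(c_1\epsilon-4\varkappa S)\frac\xi T.$$
Take $t_0=-\lfloor ST\rfloor$ and $t_2=-t_1=\lfloor T\rfloor$. Let $\bar p_t=\bar v$ for $t\le t_1$, and let $\bar p_t$ be the step mean of a $\bar v$-walk afterwards. Then $\mathbb Q$ is a reference measure on $[t_1,t_2]$. Also $\Xi\asymp\epsilon^{-2}\xi$, and Lemma 5 applies with $\delta=\epsilon^4$ and with $\delta=\epsilon^{30}$.

For $k\le n$ we have
$$2\sqrt{N\tau(t)}=8\varkappa S^2\xi\sqrt{1+s/S}\,\big(1+O(S\rho+1/n)\big),\qquad \phi_k=\frac{r}{2\varkappa^{2/3}S}\big(1+O(S^{-2})\big).$$
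Taylor expansion gives
$$\frac{\Gamma_k-\bar m}\xi=8\varkappa S^2+4\varkappa Ss-\varkappa s^2-\varkappa^{-1/3}r^2+\frac{s^3-sr^2}{2S}+O(\epsilon^2).$$
Relabel the walks so that row $k$ carries walk $k-\lfloor c_4\epsilon n/\pi\rfloor$. For $r\ge1/(2J)$, this adds $c_4\epsilon/r+O(\epsilon^2)$ to the right side. By the choice of $\bar v$ we obtain, on all sites relevant to (a),
$$\Gamma=\mathrm{const}+\Pi+\epsilon\xi P+O(\epsilon^2\xi).\tag{2.6}$$

Suppose the upper inequality in (a) fails. Then for one of finitely many $b\in(2J)^{-1}\mathbb Z$ there is an allowed set $D$ with $u-P\le b$ on $\partial D$, and with $u-P>b+1/(2J)$ at a site of $D$ with $k\ge k_0$.

Replace $D$ by the union $D^*$ of all allowed sets on whose boundary $u-P\le b$. This union has the same property. The event $\{D^*=D\}$ depends only on the values off $D$, since the boundary of a superset of $D$ does not meet $D$. We may therefore condition on $D^*$ and on the values off it.

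Consider the integer vertical shifts of the walks for which $(\Gamma-\Pi)/(\epsilon\xi)-P$ lies between $b+1/(8J)$ and $b+1/(4J)$. By (2.6) they fill an interval of length of order $\epsilon\xi$. Choose $c\epsilon^{-27}$ of them at mutual distances greater than $4\epsilon^{30}\Xi$.

For each such shift, every $Y\in B_{\epsilon^{30}}$ lies above $X$ on $\partial D^*$, and $Y^+\in B'_{\epsilon^4}$. A cut contact lies within $2\epsilon^{30}\Xi$ of the shifted $\Gamma$. These bands are disjoint. By regularity, one of them contains a number $K$ of contacts of $X$ with $\lambda_+K\le C\epsilon^{27}n^2$.

Apply the second form of Lemma 1 for each shift, to those $X$ for which its band has this property. By Lemma 5, the failure probability is at most
$$C\epsilon^{-27}\exp\big(C\epsilon^{27}n^2+\epsilon^{180}N^2-\epsilon^{24}N^2\big)\le e^{-n}.$$
The lower inequality follows in the same way from the reversed form of Lemma 1.

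*Conclusion.* Lemma 6 and (2.1) give a frame $F'$ with $d_n(F,F')\le C\epsilon$ and
$$|X-\Pi^{F'}|\le(C_2\vartheta^3\epsilon+C\epsilon^2)\xi\quad\text{for }|s|,r\le2\vartheta.$$
This region contains the box at scale $\vartheta^3n$, whose vertical unit is $\vartheta^2\xi(1+O(\epsilon))$. Thus $X$ is $\epsilon/2$-flat there. By (2.4) the new box contains at most $Cn^2$ contacts, which gives regularity if $C\lambda_0\le\vartheta^6$. ∎

#### 2.3.4 The flow of the frames

Choose $0<\gamma\le1/3000$ with $\vartheta^{3\gamma}\ge1/2$, and set
$$n_i=\vartheta^{3i}n_*,\qquad \varepsilon_i=\epsilon_*(n_i/n_*)^\gamma+n_i^{-\gamma}.$$
Then $\varepsilon_{i+1}\ge\varepsilon_i/2$ and $\max(1/n_i,\rho_i)\le\varepsilon_i^{1000}$. Also $\sum_{j\le i}\varepsilon_j\le C(\epsilon_*+n_i^{-\gamma})$. So Proposition 4 can be iterated, with $(v,\kappa)$ staying close to $(v_*,\kappa_*)$.

**Corollary 7.** *Let $\epsilon_*$ be small and $\bar n$ large. On $\mathcal F$, outside an event of probability $Ce^{-\sqrt{\bar n}}$, the following holds. If $X$ is $\epsilon_*$-regular at scale $n_*$ in $F_0=F_*$, then for every $n_i\ge\bar n$ it is $\varepsilon_i$-regular at scale $n_i$ in a frame $F_i$, and consecutive frames satisfy $d_{n_i}(F_i,F_{i+1})\le C\varepsilon_i$.*

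### 2.4 The microscopic limit

We use the theorem of Aggarwal and Huang [AH2] in the following form. Let $\mathcal L$ be a line ensemble with the Brownian Gibbs property, with variance $2$. Suppose that for each $\eta>0$ there is $K$ such that
$$\mathbb P(|\mathcal L_1(s)+s^2|\le\eta s^2+K)\ge1-\eta\quad\text{for all }s.$$
Then, in law,
$$\mathcal L_k(s)=\mathcal A_k(s)-s^2+Z_0+Z_1s,\tag{2.7}$$
with $(Z_0,Z_1)$ independent of $\mathcal A$.

We also use that $\mathcal A_k(s)+q_k\to0$ in probability as $k\to\infty$, where $q_k=(3\pi k/2)^{2/3}$ [So].

**Proposition 8.** *Let $\lambda\le0$. Suppose that $n_*\to\infty$, $\epsilon_*\to0$ and $\mathbb P(\mathcal F)\to1$. Then the edge is Airy in deterministic frames $(a_L,v_L,\kappa_*)$ with $v_L-v_*\to0$.*

*Proof.* Each term of $V$ is a convex function of $h(f+e_j)-h(f-e_j)$, so $e^{\lambda V}$ is log-supermodular. For an integer $j\ge0$, the functions $h\vee(h'-j)$ and $(h+j)\wedge h'$ have the same boundary values as $h$ and $h'$. The four functions theorem gives
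$$\mathbb P(A)\,\mathbb P(B)\le\mathbb P\{h\vee(h'-j):h\in A,\ h'\in B\}.\tag{2.8}$$
This plays the role of Sheffield's cluster swapping [Sh].

The lines of $h''=h\vee(h'-j)$ are $x''_k=\max(x_k,x'_{k+j})$. If $h,h'\in\mathcal F$ then $h''\in\mathcal F$, because $h\le h''\le h\vee h'$. We shall see that two samples with different edge positions would produce a kink in $h''$.

*Step 1: the top line is tight around its median.* Fix a time $|t|\le\ell$, and write $G_k=\zeta_*q_k$. Let $\mathcal R_n$ be the event that
$$|x_1-x_k-G_k|\le0.02\,G_n\quad\text{for all }k\le n$$
at this time. Corollary 7 gives $\mathbb P(\mathcal F\setminus\mathcal R_n)\le Ce^{-\sqrt n}$ for all large integers $n\le n_*$. For $b\in0.01\mathbb Z$, let
$$A_b=\mathcal F\cap\{x_1/G_n-b\in[0,0.01)\},\qquad B_b=\mathcal F\cap\mathcal R_n\cap\{x_1/G_n-b\in[0.5,0.56)\}.$$

Take $j=\lfloor n/2\rfloor$, $h\in A_b$ and $h'\in B_b$. Both $G_{j+1}$ and $G_{n-j}$ exceed $0.62\,G_n$. Hence $x''_1=x_1$, while
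$$x''_1-x''_{n-j}\le x_1-x'_n\le0.53\,G_n.$$
So $h''\in A_b\setminus\mathcal R_n$. Summing (2.8) over $b$, two independent samples satisfy
$$\mathbb P^{\otimes2}\big(h,h'\in\mathcal F,\ x_1'-x_1\in[0.5\,G_n,\,0.55\,G_n]\big)\le2\,\mathbb P(\mathcal F\setminus\mathcal R_n).$$
The right side is summable in $n$. On $\mathcal F\times\mathcal F$ we have $|x_1'-x_1|\le2\epsilon_*\xi_*$, so these intervals cover all large values. Thus $(x_1'-x_1)/\zeta_*$ is tight.

*Step 2: parabolic bounds.* Choose $F_L=(a_L,v_L,\kappa_*)$ so that $a_L+m_{v_L}(t)$ is a median of $X_1(t)$ at $t=0$ and at $t=\lfloor\ell_*\rfloor$. Given $\eta>0$, fix a large $\bar n$, and let $n_j$ be the last scale above $\bar n$. By Step 1 and Corollary 7, there is $K$ such that $d_{n_j}(F_j,F_L)\le K$ with probability at least $1-\eta$, for large $L$. In particular $v_L-v_*\to0$.

For $i\le j$, sum the increments of $a$ and $v$ from scale $n_j$ up to $n_i$. Sum those of $\kappa$ from $n_*$ down to $n_i$. With a new $K$, this gives
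$$d_{n_i}(F_i,F_L)\le Kn_i^{-\gamma}+C\epsilon_*.$$
Choosing $n_i\asymp\bar n+k+|s|^3$, we get on the same event, locally uniformly,
$$|\mathcal L^{F_L}_k(s)+s^2+q_k|\le K(k+|s|^3)^{2/3-\gamma}+o(1).\tag{2.9}$$

*Step 3: subsequential limits.* Apply Lemma 3 at a bounded but large scale $n_i$. Off an event of small probability, it bounds the law of the lines in any given window by a constant times the law of independent walks, restricted to be ordered. (Compare the density bounds of [Da].) By Step 2, their drifts relative to $F_L$ are bounded in the units (1.2).

Donsker's theorem and (2.9) now give tightness of $\mathcal L^{F_L}$. Every limit $\mathcal L$ is strictly ordered, because independent Brownian motions almost surely do not touch without crossing. In particular, the probability of a contact in a fixed window tends to zero.

Given the values outside a window and the absence of contacts in it, the lines are independent bridges of $v_L$-walks, conditioned to be strictly ordered. The ceiling imposed by $\mathcal G$ recedes to infinity. These bridges, centered by $m_{v_L}$, converge to Brownian bridges of variance $2$. For strictly ordered continuous boundary data, non-intersection is a continuity event of positive probability. So $\mathcal L$ has the Brownian Gibbs property, and (2.9) gives (2.7).

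*Step 4: the shift is deterministic.* Fix $s\in\{0,1\}$. Let $Z=Z_0+Z_1s$ and $W_k=\mathcal L_k(s)+s^2+q_k$, so that $W_k\to Z$ in probability. Suppose that $z<z'$ both lie in the support of $Z$. Put $\eta=(z'-z)/10$, and let $2p>0$ be the smaller of $\mathbb P(|Z-z|<\eta)$ and $\mathbb P(|Z-z'|<\eta)$.

Choose $k_1$ such that $\mathbb P(|W_k-Z|\ge\eta)<p^2/4$ for all $k\ge k_1$. Next choose $j$ with $q_{k_1+j}-q_{k_1}>20\eta$. Then choose $k_2\ge k_1$ with $q_{k_2+j}-q_{k_2}<\eta$.

Apply (2.8) to the finite-$L$ versions of the events
$$A=\{W_{k_1}<z+2\eta\},\qquad B=\{|W_{k_1+j}-z'|<2\eta,\ |W_{k_2+j}-z'|<2\eta\},$$
intersected with $\mathcal F$. Both have probability at least $p$ for large $L$. For the resulting $h''$,
$$W_{k_1}\le z+2\eta+o(1),\qquad W_{k_2}\ge z+7\eta-o(1).$$
Therefore $\mathbb P(W_{k_2}-W_{k_1}\ge4\eta)\ge p^2$ in the limit. This contradicts the choice of $k_1$.

So $Z_0$ and $Z_1$ are constants, and they can be absorbed in $a_L$ and $v_L$. Every subsequence thus has a further subsequence along which the conclusion holds. For each $L$, choose $(a_L,v_L)$ to nearly minimize $|v_L-v_*|$ plus the distance to the Airy law. The conclusion then holds along the full sequence. ∎

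**Proposition 9.** *Let $\lambda\le\lambda_0$, let $\epsilon_*$ be small, and let $n_*\to\infty$. Suppose that, with probability tending to one, $\mathcal F$ holds and $X$ is $\epsilon_*$-regular at scale $n_*$. Then the edge is Airy in random frames with $|v_L-v_*|+|\kappa_L-\kappa_*|\le C\epsilon_*+o(1)$.*

*Proof.* At any bounded scale, Lemma 3 shows as in Step 3 that the probability of regularity together with a contact in $\Omega$ tends to zero. Choose scales $n=n_i\to\infty$ slowly enough. By Corollary 7, with probability tending to one, (2.3) holds with $\epsilon=\varepsilon_i\to0$ and there is no contact in $\Omega$.

Let $D=\{|s|\le1/3,\ r\le1/3\}$ in the frame $\widehat F$. Condition on the values off $D$, and on the absence of contacts within $D\cup\partial D$. By (2.2), $V$ is then constant. So the paths $X_k+k$ on $D$ are distributed as the level lines of (1.1) with $\lambda=0$. The region is bounded by the first fixed line below, by the two end columns, and by the ceiling of $\mathcal G$.

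Outside a set of conditionings of vanishing probability, this non-interacting model satisfies the hypotheses of Proposition 8, with initial frame $\widehat F$ and initial scale $cn$ for a small constant $c$. Apply that proposition along any sequence of such conditionings. The frames it provides are functions of the values off $D$. The shift by $k$ disappears in the limit (1.2). ∎

### 2.5 Conclusion of the proofs

*Proof of Theorem 2.* Take $F_*=(0,v,\kappa)$ and $n=\rho^3L$. The hypotheses give
$$\frac{h(t,x)}n=\frac2{3\pi}\Big(-s^2-\frac{x-m_v(t)}\xi\Big)_+^{3/2}+o(1)$$
in probability, uniformly in the window, as $L\to\infty$ and then $\rho\to0$. This locates the lines with $k/n$ bounded below. The ordering and the second hypothesis locate the remaining ones. Also $X_k-x_k=O(\rho\xi)$. So for each $\epsilon$ and all small fixed $\rho$, the event $\mathcal F$ at scale $n$ has probability tending to one.

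It remains to obtain the contact bound. Let $Q_i$ be the number of contacts in the box at scale $\vartheta^{3i}n$, divided by $(\vartheta^{3i}n)^2$. Trivially $Q_0\le C\rho^{-2}$. By (2.4), a deterministic bound $Q_i\le Q$ implies, with probability tending to one,
$$Q_{i+1}\le C\vartheta^{-6}(1+\lambda_+Q).$$
If $\lambda_0$ is small, independently of $\rho$, then $\lambda_+Q_i\le1$ after finitely many steps.

A diagonal choice gives $\epsilon_*\to0$ and $n_*\to\infty$. Propositions 8 and 9 now apply. Since $\kappa_L\to\kappa$, we may replace $\kappa_L$ by $\kappa$. ∎

*Proof of Theorem 1.* We work on a slightly larger interval than $I$. Fix a small $\epsilon_*$. By (1.3) for $H_0$, there is a fixed $\rho_*\le\epsilon_*^{1000}$ such that the level curves of $H_0$ are $\epsilon_*/2$-flat at scale $n_*=\rho_*^3L$ around every point of the arc.

Let $\eta>0$. The density of (1.1) with respect to the uniform measure is at most $e^{C\lambda_0L^2}$. Hence, for $\lambda_0$ small depending on $\eta$, we have $|h(L\,\cdot)/L-H_0|\le\eta$ with probability tending to one.

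We next control the top line. A tangent to the arc lies above both endpoints of $X_1$, and $H_0$ vanishes above it. With $k=\lceil2\eta L\rceil$, there is therefore a curve $m=\mathrm{const}+m_v$, within $C(\eta+|\alpha|)L$ of the tangent, that lies above $X_k$ and above the endpoints of $X_1$.

The proof of Lemma 2 applies on the whole hexagon, because it only lowers lines. The one change is that (2.2) also counts the times at which $X_1$ touches the upper boundary. These cost a factor $e^{C\lambda_0L}\le e^k$ in each exchange, which the bound $e^{-2k}$ in that proof absorbs. Taking $M=C/\eta$ and finitely many tangents, we obtain
$$X_1/L\le g_0+C\sqrt\eta\log(1/\eta)+C|\alpha|$$
along the arc, with probability tending to one.

For small $\eta$ and $\lambda_0$, the event $\mathcal F$ thus holds simultaneously at all base times, with probability tending to one. The contact bound is automatic if $\lambda_0\le c\rho_*^2$. Proposition 9 proves item 2.

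For item 1, apply Corollary 7 with $\bar n=\sqrt L$ and take a union bound over base times. By Skorokhod's representation, $H$ is almost surely a limit of samples for which its conclusion holds at every base time.

Fix $\mathsf t_0$. Extract a subsequence along which $(a_i/L,v_i,\kappa_i)$ converges for each $i$. These limits converge as $i\to\infty$, by the bound on the increments. In the limiting frame, the samples are $C\rho^{3\gamma}$-flat at scale $\rho^3L$, for every small fixed $\rho$ and large $L$.

It follows that $X_1(L\mathsf t_0)/L$ converges to the boundary $g(\mathsf t_0)$ of $\{H=0\}$, and that the first relation in (1.3) holds with relative error $O(\mathsf d^\gamma)$. Moreover,
$$\big|g(\mathsf t_0+\mathsf t)-g(\mathsf t_0)-v\mathsf t-(\alpha\sigma^2/2-\kappa)\mathsf t^2\big|\le C|\mathsf t|^{2+3\gamma},$$
uniformly in $\mathsf t_0$. By the converse of Taylor's theorem, $g$ is $C^2$, with the derivatives stated in (1.3). Since $\kappa$ is close to $\kappa_*$ and $\alpha$ is small, $g''<0$.

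Finally let $\lambda\le0$. The measure is then monotone in its boundary values. Revealing the heights along a path from the boundary gives a martingale with bounded increments, as in [CEP]. By Azuma's inequality $(h-\mathbb Eh)/L\to0$, so every limit $H$ is deterministic. We have just verified the hypotheses of Theorem 2 along any subsequence on which $H$ and $t_L/L$ converge. That theorem and the choice of frames at the end of Proposition 8 give deterministic frames along the full sequence. ∎

## A Proof of Lemma 5

Write $\nu=N/\Theta$.

### A.1 Concentration

Let $\omega(t,i)$, for $t>t_0$ and $i\le N$, be independent Bernoulli$(\bar p_t)$ variables. By the dual RSK correspondence and Greene's theorem [KOR, O], the process $\mathbb Q$ can be realized so that
$$\Sigma_k(t):=\sum_{j\le k}Y_j(t)=\max\sum_{j\le k}\ \sum_{t_0<t'\le t}\omega(t',i_j(t')).$$
The maximum is over nondecreasing functions $i_1<\dots<i_k$.

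Replace the walks $\sum_{t'}\omega(t',i)$ by independent Brownian motions run up to time $\tau(t)$. The corresponding maximum has the law of the sum of the top $k$ eigenvalues of a GUE matrix with entry variance $\tau(t)$ [Do, BH]. By eigenvalue rigidity [EYY], its mean is $\sum_{j\le k}(\Gamma_j-\bar m)+O(k\Xi N^{-1/2})$.

We compare the two maxima by a blockwise version of the coupling in [BS, BM]. Interpolate the walks linearly and allow the paths to change rows at real times. This does not change $\Sigma_k$: sampling such paths at a uniformly shifted copy of $\mathbb Z$ gives discrete paths with the same average weight. Centering the walks subtracts exactly $k\bar m(t)$.

Divide time into $N$ blocks of length at most $2/\nu$. In each row and block, Sakhanenko's strong approximation [Sak] couples the centered walk with a Brownian motion run with the clock $\tau$, so that their maximal discrepancy $\mathsf e$ satisfies $\mathbb Ee^{c\mathsf e}\le C/\nu$. Take these couplings independent.

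Each path lies in one of at most $4^N$ monotone sequences of $2N-1$ such cells. The expected maximum of the total discrepancy along such a sequence is thus at most $CN\log(2/\nu)$. For $t\in[t_1,t_2]$ we conclude that
$$\Big|\mathbb E\Sigma_k(t)-\sum_{j\le k}\Gamma_j(t)\Big|\le Ck\Xi(\nu^{1/3}+N^{-1/2})\le Ck\Xi\delta^{10}.$$

The function $\Sigma_k(t)$ is convex and $\sqrt{k\Theta}$-Lipschitz in $\omega$. By Talagrand's inequality [T], it deviates from its mean by $z$ with probability at most $Ce^{-cz^2/(k\Theta)}$.

To make this uniform in time, let $U_k(t)$ be the total weight of the last $k$ rows up to time $t$. Extending optimal paths along these rows shows that $\Sigma_k-U_k$ is nondecreasing. Use a time grid of spacing $c\beta\Theta$, and Hoeffding's maximal inequality for $U_k$. For $\beta\ge\delta^3$ this gives
$$\mathbb Q\Big(\max_t\Big|\Sigma_k-\sum_{j\le k}\Gamma_j\Big|>\beta k\Xi\Big)\le C\delta^{-3}e^{-c\beta^2kN}.\tag{A.1}$$

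Let $j=\lfloor c'\delta^{3/2}N\rfloor$ with $c'$ small. The ordering gives
$$\frac{\Sigma_{k+j}-\Sigma_k}j\le Y_k\le\frac{\Sigma_k-\Sigma_{k-j}}j,$$
and $|\Gamma_k-\Gamma_{k\pm j}|\le C(j/N)^{2/3}\Xi$. Apply (A.1) to every $k$, with $\beta k=c'^2\delta^{5/2}N$. We obtain
$$\mathbb Q(B'_\delta)\le e^{-c\delta^5N^2}.\tag{A.2}$$

The same argument with a small multiple of $\delta$, together with (A.1) for $k=1$, shows that with probability at least $3/4$ we have $|Y_k-\Gamma_k|\le\delta\Xi/2$ for all $k\le N/2$ and all times. By the symmetry $\bar p\leftrightarrow1-\bar p$, the last walk is controlled like the first. So with probability at least $1/2$ we also have $|Y_k(t_1)-\bar m(t_1)|\le2\Xi$ for all $k$.

### A.2 Spreading the walks

The law at time $t_1$ is the Krawtchouk ensemble [KOR]. Hence the weight of a family on $[t_1,t_2]$ is proportional to
$$\Delta(y(t_1))\,\Delta(y(t_2))\prod_k\mathrm{Bin}(y_k(t_1)+N)$$
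times the Bernoulli weights of its steps. Here $\mathrm{Bin}$ is the binomial law with parameters $t_1-t_0+N-1$ and $\bar p_{t_1}$.

For an integer $1\le b\le\nu^{-1/2}$, set $Y^{(b)}_k=Y_k-bk$. This increases both Vandermonde factors and preserves the steps. Within $C\Xi$ of its mean, the increments of $\log\mathrm{Bin}$ are $O(\sqrt\nu)$. So if $|Y_k(t_1)-\bar m(t_1)|\le3\Xi$ for all $k$, then
$$\mathbb Q(Y)\le e^{Cb\sqrt\nu N^2}\,\mathbb Q(Y^{(b)}).\tag{A.3}$$
For $b=1$, the event at the end of Section A.1 is mapped injectively into $B_\delta$. This proves the first bound of the lemma.

### A.3 Exponential moments of the contacts

Take $b=\lceil\nu^{-3/10}\rceil$. All gaps of $Y^{(b)}$ are at least $b$, and the contacts of $Y$ become gaps equal to $b$.

For a configuration $y$ with spacings at least $b$, put $E_k=\sum_{j\ne k}(y_k-y_j)^{-1}$. Let $f$ be the indicator of the union of the intervals of length $b$ centered at the $y_j$. Within distance $b/4$ of $y_k$, the Hilbert transform of $f$, with kernel $1/x$, equals $bE_k+O(1)$. The Hilbert transform is bounded on $L^4$, so $\sum_kE_k^4\le CNb^{-4}$. Thus all but $CNb^{-4}$ walks have $|E_k|\le1$.

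By (2.5), the conditional odds of $e_k=1$, given the other steps, are
$$\frac{\bar p_t}{1-\bar p_t}\exp\big(E_k+O(b^{-2})\big).$$
Consider a gap equal to $b$ between two walks with $|E|\le1$. It shrinks at the next step with probability at least $c$, whatever the other walks do. The supermartingale argument of (W2) applies to these gaps. There are at most $CN\Theta b^{-4}$ other gaps equal to $b$, and at most $N$ at the final time.

Combining this with (A.3), we find for small $\lambda_0$
$$\mathbb Q(e^{8\lambda_0\mathcal C};B'_\delta)\le\exp\big(Cb\sqrt\nu N^2+CN\Theta b^{-4}+N\big)\le e^{C\delta^6N^2}.$$
The Cauchy-Schwarz inequality and (A.2) give the second bound. ∎

## B Proof of Lemma 6

Suppose the lemma fails for a sequence $u_J$, $J\to\infty$. Pass to a subsequence along which the graphs converge in Hausdorff distance. Let $\overline u$ and $\underline u$ be the upper and lower envelopes of the limit. These are the half-relaxed limits of [BP]. They are upper and lower semicontinuous respectively, and each of their values is approached along the whole subsequence.

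By (b), the envelopes are unchanged if we discard the rows $k<k_0$. By density, (a) holds with error $o(1)$ for every $P\in\mathcal P$, on sets bounded away from $r=0$ if $c_4\ne0$. We work in $\{|s|<1/2,\ r<1/2\}$.

*Step 1: comparison with general solutions.* Let $\mathcal D\varphi=0$ near a compact set in $\{r>0\}$, and let $D_J$ be sets of sites in this compact set. We claim that
$$\max_{D_J}(u_J-\varphi)\le\max_{\partial D_J}(u_J-\varphi)+o(1),\tag{B.1}$$
and likewise for minima.

Subtracting a small multiple of $s^2$, it suffices to treat $\mathcal D\varphi<0$. Suppose (B.1) fails by a fixed amount, with maximizers $p_J\to p$.

The space $\mathcal P$ is invariant under translations in $s$. At $s=0$,
$$P_{ss}=6c_2,\quad P_{sr}=-2c_3r,\quad P_r=-2c_2r-c_4/r^2,\quad P_s=c_1-c_3r^2.$$
So $\mathcal P$ realizes every second-order jet compatible with (1.4). Choose $P$ such that $P-\varphi$ vanishes to first order at $p$, with Hessian $-\frac12\mathcal D\varphi(p)\,\mathrm{Id}$. Then $P-\varphi\ge c|\cdot-p|^2$ near $p$.

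Intersect $D_J$ with a small fixed disc around $p$. On the boundary of this set, $u_J-P$ is smaller than its value at $p_J$ by a fixed amount. This contradicts (a), and proves (B.1).

We have $\mathcal D(\psi/r)=r^{-1}(\psi_{ss}+\psi_{rr})$. So (B.1) on discs shows that, for $r>0$, the function $r\overline u$ is subharmonic and $r\underline u$ is superharmonic in the plane.

*Step 2: the two envelopes agree for $r>0$.* We use planarity, as in Serrin's proof of the Harnack inequality [Se]. Suppose $\underline u(p)<\beta<\overline u(p)$. Use coordinates $(y_1,y_2)$ centered at $p$, in units of a small length $\varrho$. Let $\beta_0$ be the minimum of $\underline u$ on $[-4,4]^2$.

Take sites $p_J\to p$ with $u_J(p_J)\to\overline u(p)$. By (B.1) with $\varphi=0$, the connected component of $\{u_J>\beta\}$ containing $p_J$ leaves $[-1,1]^2$. After passing to a subsequence and rotating the coordinates by a multiple of $\pi/2$, it contains a lattice path with $|y_1|\le1$ that crosses the strip $1/4<y_2<3/4$.

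Let $D_J$ be the set of sites of the strip to the right of this path, with $y_1<3$. Define
$$\varphi=\beta_0+(\beta-\beta_0)\frac{r(p)}{2r}\cdot\frac{\sinh(2\pi(3-y_1))\cos(2\pi(y_2-\frac12))}{\sinh8\pi}.$$
Then $\mathcal D\varphi=0$. On the path, $\varphi\le\beta$. On the other three sides of $D_J$, $\varphi=\beta_0+o(1)$. By (B.1), $\underline u\ge\varphi$ in the part $1<y_1<3$ of the strip.

The function $r(\underline u-\beta_0)$ is nonnegative and superharmonic on the disc of radius $4$. The mean value inequality gives
$$\underline u(p)-\beta_0\ge c(\beta-\beta_0),$$
with $c$ independent of $\varrho$. As $\varrho\to0$, lower semicontinuity gives $\beta_0\to\underline u(p)$. This is a contradiction.

So $u_J$ converges locally uniformly in $\{r>0\}$ to a function $u$ with $|u|\le C_1$ and $ru$ harmonic. By Schwarz reflection of $ru$, the function $u$ extends analytically across $r=0$ and is even in $r$. Its derivatives on $|s|,|r|\le1/4$ are bounded in terms of $C_1$.

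*Step 3: convergence up to $r=0$.* Fix $p=(s_0,0)$ and $\eta>0$. Choose $\varrho$ such that $|u-u(p)|\le\eta/3$ for $|s-s_0|,r\le\varrho$. Let
$$P=u(p)+\eta+C_1\varrho^{-2}\big(3(s-s_0)^2-r^2\big)\in\mathcal P.$$
Take $r_1$ small, and consider the rectangle $|s-s_0|\le\varrho$, $r\le r_1$. On its side $r=r_1$, we have $u_J\le P$ for large $J$ by Step 2. On its sides $|s-s_0|=\varrho$, the same holds because $|u_J|\le C_1$. The side $r=0$ carries no boundary sites.

Hence (a) gives $\overline u(p)\le u(p)+\eta$. The lower bound is symmetric. So $u_J-u\to0$ uniformly for $|s|,r\le1/4$.

Since $u$ is even in $r$ and solves (1.4), its second-order Taylor polynomial at the origin has the form $c_0+c_1s+c_2(3s^2-r^2)$. The coefficients are bounded in terms of $C_1$. The remainder is at most $C(C_1)\vartheta^3$ for $|s|,r\le2\vartheta$. For large $C_2$, this contradicts the choice of the sequence. ∎
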